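\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=3cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\charac}{char}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divisor}{div}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
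\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}

\title{The diagonal of (3,3) complete intersections in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic $0$ or $2$, a very general complete intersection of two cubics of any positive dimension has no decomposition of the diagonal. In odd characteristic we prove this up to dimension $18$. This extends a theorem of Lange and Skauli on fivefolds in characteristic different from $2$. We also show that the torsion order of a very general such fivefold is $6$ or $12$, in every characteristic. The obstruction is a residue map on zero-cycles over higher local fields, and the equations in large dimension come from the additivity of squaring modulo $2$.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety which is rational, stably rational or retract rational has a decomposition of the diagonal. Ruling out such a decomposition therefore disproves all three properties at once. The failure can be measured by the \emph{torsion order} $\Tor(X)$, the least positive multiple of the diagonal of $X$ which decomposes. It also divides the degree of every generically finite unirational parametrization of $X$.

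Voisin \cite{Voi15} showed how to exclude a decomposition of the diagonal by degeneration, and her method was extended by Colliot-Th\'el\`ene and Pirutka \cite{CTP16}. Totaro \cite{Tot16} combined it with Koll\'ar's degenerations to positive characteristic \cite{Kol95}. Schreieder \cite{Sch19,Sch21} combined it with unramified cohomology, and reached hypersurfaces whose degree is logarithmic in the dimension. Recently the dependence on the dimension was removed, in characteristic different from $2$, by Hotchkiss \cite{Hot26} for degree at least five and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ26} for quartics.

Much less is known when all equations have degree at most three. Nicaise and Ottem \cite{NO22} proved that a very general intersection of two cubics in $\PP^7$ is stably irrational in characteristic $0$. Using an obstruction of Pavic and Schreieder \cite{PS23}, Lange and Skauli \cite{LSk23} showed that it has no decomposition of the diagonal in characteristic different from $2$. Lange and Zhang \cite{LZ25} extended this to all Fano complete intersections of dimension at least four and index at most two. For larger index their bounds require an equation of degree at least four. Ottem \cite{Ott26} treated sixfolds of type $(2,2,3)$ and $(2,2,2,2)$. A $(3,3)$ $n$-fold has index $n-3$, so these results leave its diagonal undecided for $n\geq 6$.

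Our main result removes the restriction on the dimension.

\begin{theorem}\label{thm:main}
Let $X\subset\PP^{n+2}$ be a very general complete intersection of two cubics of dimension $n\geq1$ over an uncountable algebraically closed field $k$. Assume that $\charac k\in\{0,2\}$ or that $n\leq18$. Then $X$ has no decomposition of the diagonal, and so it is not retract rational. If $n\geq4$, then $\Tor(X)$ is even.
\end{theorem}

For $n\geq4$, an argument of Roitman \cite{Roi80} shows that $\Tor(X)$ divides $36$, see \cite{CL17}. Chatzistamatiou and Levine \cite{CL17} proved that it is divisible by $3$ for very general complex $(3,3)$ fourfolds. We improve the upper bound, and for fivefolds we determine the torsion order up to a factor of two.

\begin{theorem}\label{thm:torsion}
Let $X$ be a smooth $(3,3)$ $n$-fold over an algebraically closed field of any characteristic.
\begin{enumerate}[label=(\arabic*)]
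\item If $n\geq5$, then $\Tor(X)$ divides $12$. If $n\geq11$, then $\Tor(X)$ divides $4$.
\item If $n=5$ and $X$ is very general, then $\Tor(X)$ is $6$ or $12$.
\end{enumerate}
\end{theorem}

The proof uses a single discrete valuation. It therefore also gives examples over number fields and over $\F_p(T)$, for instance fivefolds over $\Q$ whose geometric torsion order is divisible by $6$. See Corollary \ref{cor:fields}.

Several ingredients come from earlier work. Our obstruction is a local form of Merkurjev's pairing \cite{Mer08}. We apply it to quadric bundles of the kind used by Colliot-Th\'el\`ene and Ojanguren \cite{CTO89} and by Schreieder \cite{Sch19}, and to a cubic analogue as in \cite{Sch21}. In particular, the square of a sum as a coefficient, and the degeneration to a bundle with a section, are taken from \cite{Sch19}. We work with affine degenerations as in \cite{LSc24,LZ25}. The idea of lowering the degree by rescaling the normal directions of a toric variety with different weights is due to \cite{BBPZ26}. There the square of a normal coordinate is produced by a product of two quadrics, which has degree four. The new point here is how to produce these squares from two cubics.

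Section \ref{sec:prelim} collects facts on torsion orders and residues and proves the obstruction. In Section \ref{sec:main} we describe the quadric bundles to which it applies and obtain them as limits of $(3,3)$ complete intersections, first for $n\leq18$ and then for $n\geq19$. We then treat the prime $3$ and the upper bounds, and deduce the two theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notations}
A \emph{$(3,3)$ $n$-fold} is a complete intersection of two cubics in $\PP^N$, where $N=n+2$. We call it \emph{very general} if the coefficients of the two cubics are algebraically independent over the prime field.

The letter $K$ always denotes a complete discretely valued field with uniformizer $\pi$ and algebraically closed residue field $\kappa$. We normalize the absolute value by $|\pi|=1/2$.

\emph{Monomials} in the coordinates of a torus may have negative exponents. The \emph{class} of a monomial is its exponent vector modulo $2$. If $\varphi$ is a linear form, then $\varphi(\mu)$ is its value on the exponent vector of the monomial $\mu$.

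\subsection{Decomposition of the diagonal}\label{sec:diagonal}
Let $X$ be a smooth projective variety over an algebraically closed field $k$, and let $\delta_X\in\CH_0(X_{k(X)})$ be the class of the generic point. Then $\Tor(X)$ is the order of $\delta_X$ modulo the image of $\CH_0(X)$. We regard $\infty$ as divisible by every prime. The variety $X$ has a decomposition of the diagonal exactly when $\Tor(X)=1$.

We use the following standard facts, see \cite{CL17}. If $e\delta_X=z$ for a zero-cycle $z$ on $X$, then the action of correspondences gives
\begin{equation}\label{eq:action}
e\,\xi=\deg(\xi)\,z\qquad\text{for all }\xi\in\CH_0(X_F),
\end{equation}
where $F$ is any extension of a field over which the relation is defined. The torsion order does not change under extensions of algebraically closed fields. Hence all very general $(3,3)$ $n$-folds of a given characteristic have the same torsion order. By specialization of cycles, it is a multiple of the torsion order of every smooth $(3,3)$ $n$-fold of that characteristic.

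\subsection{Residues}
We write $K^M_*$ for Milnor $K$-theory, $\partial$ for the residue map of a discrete valuation, and $\mathrm N$ for norm maps. We need three properties, for which we refer to \cite[Chapters 7 and 8]{GS06}, \cite[\S2]{Ros96} and \cite{Kat86}.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} For a finite extension of complete discretely valued fields, $\partial\circ\mathrm N=\mathrm N\circ\partial$.
\item\label{K2} Let $Z$ be a normal projective curve over a field $E$ and let $\beta\in K^M_*(E(Z))$. Then $\sum_c\mathrm N_{E(c)/E}\,\partial_c\beta=0$, where $c$ runs through the closed points of $Z$.
\item\label{K3} Let $c_0$ be a point of codimension two on an excellent normal integral scheme with function field $L$, and let $\beta\in K^M_*(L)$. Then $\sum_{(Z,c)}\mathrm N_{c/c_0}\,\partial_c\partial_Z\beta=0$. Here $Z$ runs through the prime divisors containing $c_0$, and $c$ through the points above $c_0$ on the normalization of $Z$.
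\end{enumerate}

A \emph{flag} of length $j$ on a field $L$ is a sequence of $j$ discrete valuations, the first on $L$ and each later one on the residue field of its predecessor. After a choice of uniformizers it defines a valuation $\nu\colon L^*\to\Z^j$, where $\Z^j$ is ordered lexicographically. The composite of the $j$ residue maps is a homomorphism $\Res\colon K_j^M(L)\to\Z$, and
\begin{equation}\label{eq:det}
\Res\{a_1,\dots,a_j\}=\pm\det\bigl(\nu(a_1),\dots,\nu(a_j)\bigr).
\end{equation}
Indeed, the left side is multilinear and vanishes if some $\nu(a_i)$ is zero. It is alternating because $\{a,a\}=\{a,-1\}$, and it equals $\pm1$ on the uniformizers.

We call $\kappa$ a $0$-local field. A \emph{$j$-local field} is a complete discretely valued field whose residue field is $(j-1)$-local. It carries a canonical flag. A finite extension $F'$ of a $j$-local field $F$ is again $j$-local, and since $\kappa$ is algebraically closed, \ref{K1} gives
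\begin{equation}\label{eq:norm}
\Res_F\circ\,\mathrm N_{F'/F}=\Res_{F'}.
\end{equation}

\subsection{A valuation-theoretic obstruction}\label{sec:obstruction}
A \emph{flagged extension} of $K$ is a field $L\supset K$ with a flag whose first valuation restricts to a positive multiple of the valuation of $K$. This first valuation defines an absolute value on $L$ extending that of $K$. Since $\kappa^*$ is divisible, we have $\nu(K^*)=\Z\nu(\pi)$.

Let $p$ be a prime, which may be the characteristic of $\kappa$ or of $K$. We call $s_1,\dots,s_r\in L^*$ \emph{independent modulo $p$} if $\nu(s_1),\dots,\nu(s_r)$ are linearly independent in the $\F_p$-vector space $\Z^j/(p\Z^j+\Z\nu(\pi))$.

\begin{lemma}\label{lem:max}
Let $s_1,\dots,s_r$ be independent modulo $p$. Let $a_i=\lambda_i\mu_iy_i^p$, where $\lambda_i\in K$, $y_i\in L$, and the $\mu_i$ are monomials in $s_1,\dots,s_r$ whose exponent vectors are pairwise distinct modulo $p$. Then $|\sum a_i|=\max|a_i|$.
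\end{lemma}

\begin{proof}
The nonzero $a_i$ have pairwise distinct values under $\nu$.
\end{proof}

Fix $r\geq1$ and put $E=\kappa((\sigma_1))\cdots((\sigma_r))$. Choose a complete discretely valued extension $F_0$ of $K$ with uniformizer $\pi$ and residue field $E$.

\begin{proposition}\label{prop:obstruction}
Let $X$ be a smooth, projective, geometrically integral $K$-variety. Let $U\subset X$ be an affine open subset, let $\xi_1,\dots,\xi_l$ generate the $K$-algebra $\OO(U)$, and let $s_1,\dots,s_r\in\OO(U)^*$. Assume the following.
\begin{enumerate}[label=(\alph*)]
\item There is no point of $U$ over a flagged extension of $K$ at which $\max_i|\xi_i|=1$ and $s_1,\dots,s_r$ are independent modulo $p$.
\item There is a point $P_0\in U(F_0)$ at which $\max_i|\xi_i|\leq1$ and each $s_i$ is a unit with residue $\sigma_i$.
\end{enumerate}
Then $p$ divides $\Tor(X_{\overline K})$.
\end{proposition}

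\begin{proof}
Suppose that $e\delta_X=z$ over $\overline K$. This relation is defined over a finite extension $K_1/K$, and we may assume that $z$ is a combination of $K_1$-points. A uniformizer $\pi_1$ generates $K_1$ over $K$ and satisfies an Eisenstein equation. Hence $F=F_0\otimes_KK_1$ is an $(r+1)$-local field with uniformizer $\pi_1$ and residue field $E$. For a closed point $P\in U_F$ define $\psi(P)\in\Z/p$ by
\[
\psi(P)=\begin{cases}\Res_{F(P)}\{\pi_1,s_1(P),\dots,s_r(P)\}&\text{if }\max_i|\xi_i(P)|\leq1,\\0&\text{otherwise.}\end{cases}
\]
By \eqref{eq:det} we have $\psi(P_0)=\pm1$, and $\psi$ vanishes on points defined over $K_1$. We show that $\psi$ respects rational equivalence. Restricting \eqref{eq:action} with $\xi=[P_0]$ to $U_F$ and applying $\psi$ then gives $p\mid e$.

Let $C\subset U_F$ be an integral closed curve and let $\phi\in F(C)^*$. Let $B$ be the integral closure of $\OO_F[\xi_1,\dots,\xi_l]$ in $F(C)$. Then $\mathcal C=\Spec B$ is normal, flat and of finite type over the valuation ring $\OO_F$, and its generic fibre is the normalization $\tilde C$ of $C$. Put $\beta=\{\phi,\pi_1,s_1,\dots,s_r\}$. Apply $\Res$ to \ref{K3} at every closed point of the special fibre and add up. By \eqref{eq:norm} we obtain
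\begin{equation}\label{eq:sum}
\sum_{(Z,c)}\Res_{E(c)}\partial_c\partial_Z\beta=0,
\end{equation}
where $Z$ runs through the prime divisors of $\mathcal C$, and $c$ through the closed points of the normalization $\tilde Z$ that lie over the special fibre.

Suppose that $Z$ is the closure of a closed point $P\in\tilde C$. The valuation of $F$ extends uniquely to $F(P)$. Hence $Z$ meets the special fibre if and only if $\max_i|\xi_i(P)|\leq1$, and in that case $\tilde Z=\Spec\OO_{F(P)}$. Up to a sign independent of $P$, its contribution is then
\[
\ord_P(\phi)\cdot\Res_{F(P)}\{\pi_1,s_1(P),\dots,s_r(P)\}.
\]
By \eqref{eq:norm}, these divisors together contribute $\pm\psi(\divisor\phi)$ modulo $p$.

Now let $Z$ be a component of the special fibre, and let $\overline Z$ be its normal projective model over $E$. By \ref{K2} and \eqref{eq:norm}, its contribution to \eqref{eq:sum} is
\[
-\sum_{c\in\overline Z\setminus\tilde Z}\Res_{E(c)}\partial_c\partial_Z\beta.
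\]
For each such $c$, the valuations $\ord_Z$ and $\ord_c$, followed by the flag of $E(c)$, make $F(C)$ a flagged extension of $K$. All $\xi_i$ are regular along $Z$. The ring $\OO(\tilde Z)$ is integral over $E[\xi_1,\dots,\xi_l]$ and $c\notin\tilde Z$, so some $\xi_i|_Z$ has a pole at $c$ and in particular is not zero. Thus $\max_i|\xi_i|=1$. By (a), applied to the generic point of $C$, the vectors $\nu(\pi_1),\nu(s_1),\dots,\nu(s_r)$ are linearly dependent modulo $p$. By \eqref{eq:det} the term belonging to $c$ is divisible by $p$. Hence \eqref{eq:sum} gives $\psi(\divisor\phi)=0$.
\end{proof}

We will verify the hypotheses for simple equations, in a way that survives small perturbations. Let $Y=\Gm^a\times\A^{N-a}$, with torus coordinates $x_i$ and affine coordinates $y_j$. For a point over a flagged extension put
\[
\|x\|=\max_i\max(|x_i|,|x_i|^{-1}),\qquad\|(x,y)\|=\max(\|x\|,\max_j|y_j|).
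\]
In the next two definitions $\pi$ is a variable, which is evaluated at the uniformizer of $K$.

\begin{definition}\label{def:model}
A \emph{$p$-model of dimension $N-2$} consists of $g_1,g_2\in\Z[\pi][x^{\pm1},y]$ and monomials $s_1,\dots,s_r$ in $x$, with $r\geq1$, satisfying the following conditions.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} There are a power of two $\rho\geq1$ and a real number $\varepsilon>0$, both independent of $K$, such that $\max(|g_1|,|g_2|)\geq\varepsilon$ at every point of $Y$ over a flagged extension of $K$ at which $\|(x,y)\|=\rho$ and $s_1,\dots,s_r$ are independent modulo $p$.
\item\label{M2} For every $\kappa$, the reductions of $g_1,g_2$ modulo $\pi$ have a common zero in $Y(E)$ at which $s_i=\sigma_i$ for all $i$ and their Jacobian matrix has rank two.
\end{enumerate}
\end{definition}

Let $t$ be another variable. We write $O(t^e)$ for an element of $t^e\Z[\pi,t][x^{\pm1},y]$.

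\begin{definition}
The model is \emph{realized by cubics} if there are polynomials $f_1,f_2$ of degree at most three on $\A^N$ with coefficients in $\Z[\pi,t^{\pm1}]$, an open immersion $\Phi\colon Y\to\A^N$ over $\Z[t^{\pm1}]$, and a matrix $T\in\mathrm{GL}_2(\Z[t^{\pm1}][x^{\pm1},y])$ such that
\[
T\begin{pmatrix}\Phi^*f_1\\ \Phi^*f_2\end{pmatrix}=\begin{pmatrix}g_1+O(t)\\ g_2+O(t)\end{pmatrix}.
\]
It is \emph{realized by cubics modulo $2$} if this identity holds after reducing the coefficients modulo $2$.
\end{definition}

\begin{cor}\label{cor:open}
Suppose that a $p$-model of dimension $n\geq1$ is realized by cubics, and let $K$ be arbitrary. Then there is a set $\Omega$ of pairs of cubic forms on $\PP^{n+2}_K$, open in the valuation topology and containing a pair with coefficients in $\Z[\pi^{\pm1}]$, such that $p\mid\Tor(X_{\overline K})$ for every smooth $(3,3)$ $n$-fold $X$ defined by a pair in $\Omega$.

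If the model is realized by cubics modulo $2$, the same holds for all $K$ in which $|2|$ is less than a positive constant depending only on the model and its realization.
\end{cor}

\begin{proof}
We identify cubic forms with polynomials of degree at most three on $\A^N$. There is a finite set $\Sigma$ containing the monomials in $x,y$ that occur in $g=(g_1,g_2)$ or in $g'=T\Phi^*f'$, for any pair $f'$ of such polynomials. Choose $0<\eta\leq1$ with $\eta\,|\mu(x,y)|<\varepsilon$ whenever $\mu\in\Sigma$ and $\|(x,y)\|=\rho$. Substitute $t=\pi^M$, where $2^{-M}<\eta$. Let $\Omega$ be the open set of all $f'$ for which every coefficient of $g'-g$ has absolute value less than $\eta$. It contains $f=(f_1,f_2)$. In the second case $T\Phi^*f-g$ has the additional summand $2g''$, with $g''$ a fixed pair over $\Z[\pi^{\pm1}]$, so $f\in\Omega$ once $|2|$ is small enough.

Let $f'\in\Omega$ define a smooth $(3,3)$ $n$-fold $X$. Then $\Phi$ identifies $U=\{g'=0\}\subset Y_K$ with an open subset of $X$. Write $\rho=2^e$ and take the functions $\pi^ex_i^{\pm1}$ and $\pi^ey_j$ as generators of $\OO(U)$. At a point of $U$ with $\|(x,y)\|=\rho$ we have $|g_i|=|g_i-g_i'|<\varepsilon$. So \ref{M1} gives condition (a) of Proposition \ref{prop:obstruction}. Since $g'\equiv g$ modulo $\pi$, Hensel's lemma lifts the point in \ref{M2} to an $\OO_{F_0}$-point. This gives (b).
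\end{proof}

\section{The diagonal of a very general (3,3) complete intersection does not decompose}\label{sec:main}

We first explain the construction. Our $2$-models are quadric bundles over a torus. Their main terms are $b_iy_i^2$, where the $b_i$ are monomials of distinct classes, and their remaining terms have large degree. To lower the degree, we introduce for suitable monomials $\mu$ a coordinate $\xi=\mu+t^ey$ on $\A^N$. Then $\mu$ is approximately a linear form. In exchange, the equations have to supply a term $by^2=t^{-2e}b(\xi-\mu)^2$, where $b$ has a class that has not been used before.

Up to dimension $18$ we obtain these terms from the following observation. If $q$ is a quadric, $u$ is a coordinate and $P_1,P_2$ are cubics, then the equations $q=P_2+uP_1=0$ are a limit of two cubic equations. In higher dimension we use instead that on the cubic $w=\sum z_l^3$ we have
\begin{equation}\label{eq:key}
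wv^2+\sum_lz_l\xi_l^2\equiv\sum_lz_l(\xi_l-vz_l)^2\pmod 2.
\end{equation}
The left side is a cubic. The right side supplies the required terms for all the products $vz_l$ at once. We apply this identity once for each of an unbounded number of variables $v$.

\subsection{Quadric bundles over a torus}

\begin{proposition}\label{prop:quadric}
Let $b_0,\dots,b_k,m$ be monomials in $x_1,\dots,x_r$, put $b=m/b_0$, and let $\ell$ be a sum of monomials. Assume that
\begin{enumerate}[label=(\roman*)]
\item the classes of $b_0,\dots,b_k,b$ are pairwise distinct;
\item the classes of the monomials of $\ell$ are pairwise distinct;
\item $\varphi(m)<2\max_\mu\varphi(\mu)$ for every nonzero linear form $\varphi\colon\Z^r\to\R$, where $\mu$ runs through the monomials of $\ell$.
\end{enumerate}
Then the polynomials
\begin{equation}\label{eq:model}
g_1=y',\qquad g_2=\sum_{i=0}^kb_iy_i^2+my_0+\pi b\ell^2
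\end{equation}
on $\Gm^r\times\A^{k+2}$, together with $s_i=x_i$, form a $2$-model.
\end{proposition}

\begin{proof}
For \ref{M2} take $x_i=\sigma_i$ and $y'=y_0=\dots=y_k=0$. The derivatives with respect to $y'$ and $y_0$ show that the Jacobian matrix has rank two.

For \ref{M1}, consider a point at which $x_1,\dots,x_r$ are independent modulo $2$. By Lemma \ref{lem:max},
\[
|\ell|=\max_\mu|\mu|,\qquad|g_2-my_0|=H:=\max\bigl(|b_0y_0^2|,\dots,|b_ky_k^2|,|\pi b\ell^2|\bigr)>0.
\]
By (iii) and homogeneity, there is a constant $\gamma>0$ with $|\ell^2/m|\geq\|x\|^\gamma$. Hence there is a constant $\rho_0$ such that $|m|<|\pi\ell^2|$ whenever $\|x\|>\rho_0$. Suppose that $\|(x,y)\|=\rho>\rho_0$. If $|y'|=\rho$, then $|g_1|=\rho$. Otherwise there are two cases.

If $\|x\|>\rho_0$, then $|my_0|^2=|b_0y_0^2|\cdot|bm|<H^2$. If $\|x\|\leq\rho_0$, then $\max_i|y_i|=\rho$. So $H\geq c\rho^2$ and $|my_0|\leq c'\rho$, with positive constants $c,c'$ independent of $\rho$. For $\rho$ large we again have $|my_0|<H$.

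In both cases $|g_2|=H\geq|\pi b|\max_\mu|\mu|^2$. This is bounded below by a positive constant depending only on $\rho$ and the monomials.
\end{proof}

\subsection{Dimensions 4 to 18}

\begin{proposition}\label{prop:small}
For $4\leq n\leq18$ there is a $2$-model of dimension $n$ which is realized by cubics.
\end{proposition}

\begin{proof}
In both cases below, $u$ is a coordinate of the torus as well as of $\A^N$. Call a polynomial $h$ on $\A^N$ \emph{admissible} if $h=P_2+uP_1$ with $\deg P_1,\deg P_2\leq3$. We will give a chart $\Phi$, a quadric $q$ and an admissible $h$ such that $\Phi^*q$ is a unit times $y'$ and $\Phi^*h=g_2+O(t)$, with $g_2$ as in Proposition \ref{prop:quadric}. This suffices. Indeed, for large $e$ put
\[
f_1=q+t^eP_1,\qquad f_2=P_2-t^{-e}uq.
\]
Then $\Phi^*f_1$ is a unit times $y'+O(t)$, and $f_2+t^{-e}uf_1=h$. From now on we omit $\Phi^*$.

\medskip
\textit{Case 1: $4\leq n\leq9$.} The torus has coordinates $u,v,z$. On $\A^N$ we use coordinates $u,Z_0,Z_1,Z_2,\xi_1,\xi_2$ and $n-4$ further coordinates $\zeta_j$, which are also affine coordinates of $Y$. The chart is
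\[
Z_0=z,\quad Z_1=zv,\quad Z_2=z(v^2+t^3y'),\quad\xi_1=v+ty_0,\quad\xi_2=zuv+ty_1.
\]
It is an isomorphism onto $\{uZ_0Z_1\neq0\}$. Put $q=Z_0Z_2-Z_1^2=t^3z^2y'$. Let $B_1,\dots,B_5$ be $u,\xi_1,Z_1,uZ_0,\xi_2$. The polynomial
\begin{align*}
h={}&t^{-2}(Z_0\xi_1^2-2Z_1\xi_1+Z_2)+t^{-2}(\xi_2-uZ_1)^2+\sum_{j\leq n-4}B_j\zeta_j^2\\
&+t^{-1}u\xi_1(Z_0\xi_1-Z_1)+\pi u\xi_1(1+u+\xi_1+Z_0+\xi_2)^2
\end{align*}
is admissible. Up to $O(t)$ it has the form \eqref{eq:model}, with
\[
m=zuv,\quad b_0=z,\quad b=uv,\quad\ell=1+u+v+z+zuv.
\]
The coefficient of $y_1^2$ is $1$, and those of the $\zeta_j^2$ are taken from $u,v,zv,zu,zuv$. So (i) and (ii) hold.

\medskip
\textit{Case 2: $10\leq n\leq18$.} The torus has coordinates $u,v,w,z$. On $\A^N$ we use $u$, the six entries of a symmetric matrix $M=(M_{ij})_{0\leq i,j\leq2}$, coordinates $\xi_1,\dots,\xi_5$, and $n-10$ further coordinates $\zeta_j$. Put $t_i=t^{3^{5-i}}$ for $0\leq i\leq5$. The chart is
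\begin{gather*}
M_{00}=z,\quad M_{01}=zv,\quad M_{02}=zw,\quad M_{22}=z(w^2+t_0y_6),\quad M_{12}=z(vw+t_0^2y_7),\\
M_{11}=z\bigl(v^2-t_0^3vy_6+t_0^4(y'+wy_7)\bigr),\qquad\xi_i=\mu_i+t_iy_i\quad(1\leq i\leq5),
\end{gather*}
with $\mu_i$ as in the table below. It is an isomorphism onto $\{uM_{00}M_{01}M_{02}\neq0\}$. Direct substitution gives
\begin{align*}
q&:=M_{00}M_{11}-M_{01}^2+t_0^2(M_{01}M_{22}-M_{02}M_{12})=t_0^4z^2y',\\
-t_0^{-4}\det M&=z^3vy_6^2+z^3y_7^2+O(t_0).
\end{align*}
Consider the following admissible polynomials $G_i$.
\[
\begin{array}{c|c|c|l}
i&\mu_i&b_i&G_i\\ \hline
1&zv^2w&zu&u(M_{00}\xi_1^2-2M_{01}M_{12}\xi_1+M_{11}M_{12}^2)\\
2&v&zw&M_{02}\xi_2^2-2M_{12}\xi_2+\xi_1\\
3&w&zuv&u(M_{01}\xi_3^2-2M_{12}\xi_3+M_{22}\xi_2)\\
4&vw&zuw&u(M_{02}\xi_4^2-2M_{12}\xi_3\xi_4+\xi_1\xi_3^2)\\
5&zuvw&1&(\xi_5-uM_{12})^2
\end{array}
\]
Replacing the entries of $M$ and the $\xi_j$ with $j<i$ by their values at $t=0$ turns $G_i$ into $b_i(\xi_i-\mu_i)^2$. This causes an error $O(t_{i-1})=O(t_i^3)$. Hence $t_i^{-2}G_i=b_iy_i^2+O(t)$.

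Let $B_1,\dots,B_8$ be $u,\xi_2,\xi_3,u\xi_3,\xi_4,u\xi_4,M_{12},\xi_5$. The polynomial
\begin{align*}
h={}&-t_0^{-4}\det M+\sum_{i=1}^5t_i^{-2}G_i+\sum_{j\leq n-10}B_j\zeta_j^2\\
&+t_2^{-1}u\xi_2(M_{02}\xi_2-M_{12})+\pi u\xi_2(1+u+\xi_2+\xi_3+M_{00}+\xi_5)^2
\end{align*}
is admissible. Up to $O(t)$ it has the form \eqref{eq:model}, with $y_2$ in the role of $y_0$ and
\[
m=zuvw,\quad b=uv,\quad\ell=1+u+v+w+z+zuvw.
\]
The coefficients of $y_1^2,\dots,y_7^2$ have the classes of $zu,zw,zuv,zuw,1,zv,z$. Those of the $\zeta_j^2$ are taken from $u,v,w,uw,vw,uvw,zvw,zuvw$. Together with $b$, this lists each of the sixteen classes once. So (i) holds, and (ii) is clear.

\medskip
We check (iii) in Case 2; in Case 1 omit $w$. For every linear form $\varphi$,
\[
2\max_\mu\varphi(\mu)\geq\max\bigl(0,\varphi(u),\varphi(v),\varphi(w)\bigr)+\max\bigl(\varphi(z),\varphi(m)\bigr)\geq\varphi(m).
\]
Equality on the right forces $\varphi(u),\varphi(v),\varphi(w)\leq0$ and $\varphi(uvw)\geq0$, so these three values vanish. Equality on the left then forces $\varphi(z)=0$.
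\end{proof}

\subsection{Dimensions at least 19}

Fix $d\geq4$ and consider the torus with coordinates $\tau,z_1,\dots,z_d$. Put $\alpha=d-3$ and $\beta=d-2$. We will apply Proposition \ref{prop:quadric} with
\begin{equation}\label{eq:data}
\begin{gathered}
b_0=\tau z_\alpha z_\beta,\qquad b=z_{d-1}z_d,\qquad m=b_0b,\\
\ell=(1+\tau)\Bigl(1+\sum_{l=1}^dz_l^3+\sum_{j=1}^{d-4}\gamma_j\Bigr),\qquad\text{where }\gamma_j=\frac{\tau z_\alpha^2z_\beta}{z_j}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:interior}
The data \eqref{eq:data} satisfy conditions (ii) and (iii) of Proposition \ref{prop:quadric}.
\end{lemma}

\begin{proof}
The monomials of $\ell$ have the classes of $1$, $z_l$, $z_jz_\beta$ and of their products with $\tau$. This gives (ii).

Let $\varphi$ be a linear form, and let $H\geq0$ be its maximum on the monomials $1$, $z_l^3$, $\gamma_j$. Since $\varphi(z_l)\leq H/3$, we have
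\[
\varphi(m)=\varphi(\tau)+\sum_{l=d-3}^d\varphi(z_l)\leq\varphi(\tau)+\tfrac43H\leq2\max(0,\varphi(\tau))+2H=2\max_\mu\varphi(\mu).
\]
Suppose that equality holds. Then $H=0$, $\varphi(\tau)=0$, and $\varphi(z_l)=0$ for $l\geq d-3$. For $j\leq d-4$ we get both $\varphi(z_j)\leq0$ and $-\varphi(z_j)=\varphi(\gamma_j)\leq0$. Hence $\varphi=0$.
\end{proof}

The identity \eqref{eq:key} will make the monomials in
\[
A_0=\{1,\tau\}\cup\{z_l,\ \tau z_l:1\leq l\leq d\}\cup\{z_kz_l:1\leq k\leq l\leq d,\ k<d\}
\]
approximately linear. We still need $b_0$ and the $\gamma_j$. The next lemma adjoins them one at a time, and it allows additional steps which serve to adjust the dimension.

\begin{lemma}\label{lem:chains}
Let $\max(1,3d-13)\leq s\leq\binom d2+2$. There are distinct monomials $\mu_1,\dots,\mu_s\notin A_0$ and monomials $c_1,\dots,c_s$ with the following properties, where $A_i=A_0\cup\{\mu_1,\dots,\mu_i\}$.
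\begin{enumerate}[label=(\arabic*)]
\item We have $c_i\in A_{i-1}$, and $c_i\mu_i^2$ is a product of three elements of $A_{i-1}$ or $\tau^2$ times such a product.
\item The set $A_s$ contains $b_0$ and $\gamma_1,\dots,\gamma_{d-4}$.
\item The classes of $c_1,\dots,c_s,b_0$ are pairwise distinct. They differ from the classes of all $z_l$, $\tau z_l$ and $z_kz_l$ with $k<l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g=d-4$. We construct two sequences of monomials, each starting in $A_0$. The pairs $(c_i,\mu_i)$ are the pairs of consecutive members of the first sequence, followed by those of the second.

Let $J$ be a set of pairs $(k,l)$ with $1\leq k<l\leq d$ which
\begin{itemize}
\item contains $(\alpha,\beta)$, and $(j-1,j)$ for $2\leq j\leq g$;
\item contains no $(j,\beta)$ with $1\leq j\leq g$, and no $(j,\alpha)$ with $1\leq j\leq g-1$.
\end{itemize}
The first sequence starts with $\tau$ and then runs through the monomials $\tau z_kz_l$ with $(k,l)\in J$, ending with $b_0$. Here (1) holds because $c_i\mu_i^2=\tau^2\cdot c_i\cdot z_kz_l\cdot z_kz_l$.

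The second sequence is
\[
\theta_1,\gamma_1,\theta_2,\gamma_2,\dots,\theta_g,\gamma_g,\qquad\text{where }\theta_1=z_1^2\text{ and }\theta_j=\frac{\tau z_j^2z_{j-1}}{z_\alpha}\text{ for }j\geq2.
\]
For $g=0$ it consists of $\theta_1$ alone. Property (1) follows from the identities below, in which $2\leq j\leq g$:
\begin{align*}
\theta_1\gamma_1^2&=\tau^2\cdot z_\alpha^2\cdot z_\alpha z_\beta\cdot z_\alpha z_\beta,\\
\gamma_{j-1}\theta_j^2&=\tau^2\cdot\tau z_{j-1}z_j\cdot z_jz_\beta\cdot z_j^2,\\
\theta_j\gamma_j^2&=\tau^2\cdot\tau z_\alpha z_\beta\cdot z_\alpha z_\beta\cdot z_{j-1}z_\alpha.
\end{align*}

If $J$ is as large as possible, we may also append $\omega$, or both $\omega$ and $\tau\omega$, to the second sequence. Here $\omega=z_gz_\beta z_d/z_\alpha$, with $z_0=1$. Indeed,
\[
\gamma_g\omega^2=\tau z_\beta z_d\cdot z_\beta z_d\cdot z_gz_\beta\quad(g\geq1),\qquad\theta_1\omega^2=1\cdot z_2z_4\cdot z_2z_4\quad(g=0),
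\]
and $\omega(\tau\omega)^2=\tau^2\omega^3$.

Property (2) is clear. The members of the first sequence have the classes of $\tau$ and of $\tau z_kz_l$ with $(k,l)\in J$. The monomials $\theta_1$, $\gamma_j$ and $\theta_j$ $(j\geq2)$ have the classes of $1$, $\tau z_jz_\beta$ and $\tau z_{j-1}z_\alpha$. In $\omega$ at least three of the $z_l$ have odd exponent. By the choice of $J$, all members of the two sequences have distinct classes, no $\mu_i$ lies in $A_0$, and (3) holds.

Finally we count. For $g\geq1$ the second sequence has $2g-1$ steps, and $|J|$ takes every value from $g$ to $\binom d2-(2g-1)$. This gives every $s$ from $3g-1=3d-13$ to $\binom d2$. For $g=0$ we get every $s$ from $1$ to $\binom d2$. The monomials $\omega$ and $\tau\omega$ give two more values.
\end{proof}

\begin{proposition}\label{prop:large}
For every $n\geq19$ there is a $2$-model of dimension $n$ which is realized by cubics modulo $2$.
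\end{proposition}

\begin{proof}
\textit{Step 1. The dimension.} We can write
\[
n=\frac{d(d+5)}2+s,\qquad d\geq4,\qquad\max(1,3d-13)\leq s\leq\binom d2+2.
\]
Indeed, $d=4,5,6$ give the intervals $[19,26]$, $[27,37]$, $[38,50]$. In general there is no gap between the intervals for $d$ and $d+1$ if $4d-7\leq\binom d2+3$, that is, if $(d-4)(d-5)\geq0$. This holds for every integer $d$. Choose $\mu_i$ and $c_i$ as in Lemma \ref{lem:chains}.

\medskip
\textit{Step 2. The chart.} Let $A'=A_s\setminus\{1,\tau,z_1,\dots,z_d\}$. On $\A^N$ we use the coordinates $\tau,z_1,\dots,z_d,w,y_0$ and one coordinate $[\mu]$ for each $\mu\in A'$. Their number is
\[
(d+3)+\Bigl(d+\binom{d+1}2-1+s\Bigr)=n+2.
\]
For $\mu\in\{1,\tau,z_1,\dots,z_d\}$ put $[\mu]=\mu$. Thus $[\mu]$ has degree at most one for every $\mu\in A_s$.

Give $\tau z_l$ the \emph{level} $0$, give $z_kz_l$ with $k\leq l$ the level $k$, and give $\mu_i$ the level $d-1+i$. Put $D=d-1+s$ and $t_j=t^{3^{D-j}}$ for $0\leq j\leq D$, so that $t_{j-1}=t_j^3$. The chart $\Phi$ leaves $\tau$, the $z_l$ and $y_0$ unchanged and is given by
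\[
w=\sum_{l=1}^dz_l^3+t_0y',\qquad[\mu]=\mu+t_jy_\mu\quad\text{for $\mu\in A'$ of level $j$}.
\]
It is an isomorphism onto $\{\tau z_1\cdots z_d\neq0\}$. We omit $\Phi^*$, and $\equiv$ denotes congruence modulo $2$.

\medskip
\textit{Step 3. The squares.} By \eqref{eq:key} with $v=\tau$, the cubic $G_0=w\tau^2+\sum_lz_l[\tau z_l]^2$ satisfies
\begin{equation}\label{eq:G0}
G_0\equiv\tau^2\Bigl(w-\sum_lz_l^3\Bigr)+t_0^2\sum_{l=1}^dz_l\,y_{\tau z_l}^2.
\end{equation}
Put $\lambda_1=\tau$ and $\lambda_k=z_{k-1}$ for $k\geq2$. For $1\leq k\leq d-1$ define the cubic
\[
G_k=w\,z_k\,[\lambda_kz_k]+\sum_{l=1}^d[\lambda_kz_l]\,[z_kz_l]^2.
\]
All $\lambda_kz_l$, and all $z_kz_l$ with $l<k$, have level at most $k-1$. Therefore
\begin{equation}\label{eq:Gk}
\begin{split}
G_k&\equiv\lambda_kz_k^2\sum_lz_l^3+\sum_l\lambda_kz_l(z_kz_l)^2+t_k^2\sum_{l\geq k}\lambda_kz_l\,y_{z_kz_l}^2+O(t_{k-1})\\
&\equiv t_k^2\sum_{l\geq k}\lambda_kz_l\,y_{z_kz_l}^2+O(t_k^3).
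\end{split}
\end{equation}
For $1\leq i\leq s$ write $c_i\mu_i^2=\tau^{2e}\mu'\mu''\mu'''$ with $e\in\{0,1\}$ and $\mu',\mu'',\mu'''\in A_{i-1}$. For $j=d-1+i$ put
\[
G_j=[c_i][\mu_i]^2+\tau^{2e}[\mu'][\mu''][\mu'''].
\]
Since $[\mu]=\mu+O(t_{j-1})$ for all $\mu\in A_{i-1}$, we have
\begin{equation}\label{eq:Gj}
G_j\equiv t_j^2c_i\,y_{\mu_i}^2+O(t_j^3).
\end{equation}

\medskip
\textit{Step 4. The two cubics.} Put
\[
h=\sum_{j=1}^Dt_j^{-2}G_j+[b_0]y_0^2+[b_0][b]y_0+\pi(1+\tau^2)[b]\Bigl(1+w+\sum_{j=1}^{d-4}[\gamma_j]\Bigr)^2.
\]
We can write $h=P_2+\tau^2P_1$, where $P_1,P_2$ have degree at most three and coefficients in $t_1^{-2}\Z[\pi,t]$. Define
\[
f_1=w-\sum_lz_l^3+t_0^2P_1,\qquad f_2=t_0^{-2}G_0+P_2.
\]
Both have degree at most three. Since $t_0=t_1^3$, we have
\[
t_0^{-1}f_1=y'+t_0P_1=y'+O(t).
\]
By \eqref{eq:G0}, \eqref{eq:Gk} and \eqref{eq:Gj},
\[
f_2+t_0^{-2}\tau^2f_1\equiv\sum_lz_l\,y_{\tau z_l}^2+h\equiv g_2+O(t),
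\]
where
\[
g_2=\sum_{l=1}^dz_l\,y_{\tau z_l}^2+\sum_{k=1}^{d-1}\sum_{l=k}^d\lambda_kz_l\,y_{z_kz_l}^2+\sum_{i=1}^sc_i\,y_{\mu_i}^2+b_0y_0^2+my_0+\pi b\ell^2.
\]
The coefficients in the first two sums are the $z_l$, the $\tau z_l$, and all $z_kz_l$ with $k<l$ except $b=z_{d-1}z_d$. Each of them occurs once. Together with Lemma \ref{lem:chains}(3), this gives condition (i) of Proposition \ref{prop:quadric}. The other two conditions hold by Lemma \ref{lem:interior}. Hence $(y',g_2)$ is a $2$-model, and $f_1,f_2$ realize it modulo $2$.
\end{proof}

\subsection{The prime 3}

\begin{proposition}\label{prop:three}
There is a $3$-model of dimension $5$ which is realized by cubics.
\end{proposition}

\begin{proof}
Let $Y=\Gm^5\times\A^2$ have torus coordinates $u_1,u_2,u_3,v_1,v_3$ and affine coordinates $y_1,y_2$. Put $v_2=1$, $m_1=u_1u_2v_1$ and $m_2=u_3v_2v_3$, and define
\[
g_1=m_1+y_1^3+\pi\sum_{i=1}^3u_iv_i^2,\qquad g_2=m_2+y_2^3+\pi\sum_{i=1}^3u_i^2v_i,\qquad s_i=\frac{u_i}{v_i}\quad(1\leq i\leq3).
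\]
These polynomials are cubics on $\A^7\supset Y$, so only Definition \ref{def:model} has to be checked.

For \ref{M2} take $v_1=\sigma_1\sigma_2$, $v_3=\sigma_3$, $u_i=\sigma_iv_i$, $y_1=-\sigma_1\sigma_2$ and $y_2=-\sigma_3$. Modulo $\pi$, the Jacobian matrix with respect to $u_1,u_3$ is diagonal and invertible.

For \ref{M1}, consider a point with $\|(x,y)\|=\rho$ at which $s_1,s_2,s_3$ are independent modulo $3$. Since $u_iv_i^2=s_iv_i^3$ and $u_i^2v_i=s_i^2v_i^3$, Lemma \ref{lem:max} shows that $|g_j-m_j|$ is the largest absolute value of one of its four terms. In particular it is at least $\varepsilon:=\rho^{-3}/2$. Suppose that $|g_1|,|g_2|<\varepsilon$. Then $|g_j-m_j|=|m_j|$, so
\[
|u_iv_i^2/m_1|\leq2,\qquad|u_i^2v_i/m_2|\leq2,\qquad|y_j|^3\leq|m_j|.
\]
The six quotients have product $1$. Hence each has absolute value between $2^{-5}$ and $2$.

Their exponent vectors span $\Q^5$. Indeed, if a linear form $\varphi$ vanishes on all six, then $\varphi(u_i)$ and $\varphi(v_i)$ do not depend on $i$. Thus $\varphi(v_i)=\varphi(v_2)=0$, and then $\varphi(u_1)=\varphi(m_1)=2\varphi(u_1)$ gives $\varphi=0$. It follows that $\|x\|$, and with it $\|(x,y)\|$, is bounded by an absolute constant. This is a contradiction for $\rho$ large.
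\end{proof}

\subsection{Upper bounds}

Intersections with hypersurfaces are taken in the sense of pseudo-divisors \cite[Chapter 2]{Ful98}, so they need not be proper. We begin with Roitman's argument \cite{Roi80}, in a form that allows arbitrary equations.

\begin{lemma}\label{lem:roitman}
Let $Z\subset\PP^m_F$ be defined by forms $f_1,\dots,f_c$ of positive degrees $d_i$ with $\sum d_i\leq m$. Let $\zeta\in\CH_0(Z)$ be the intersection of a $c$-dimensional linear subspace with these $c$ hypersurfaces. Then every $P\in Z(F)$ satisfies
\[
\prod d_i!\cdot[P]=\prod(d_i-1)!\cdot\zeta\quad\text{in }\CH_0(Z).
\]
\end{lemma}

\begin{proof}
Take $P=[1:0:\dots:0]$ and write $f_i=\sum_{j=1}^{d_i}x_0^{d_i-j}f_{ij}(x_1,\dots,x_m)$. Let $W$ be defined by the $f_{ij}$ with $j<d_i$. These are at most $m-c$ equations, so $W$ supports a $c$-cycle of degree $\prod(d_i-1)!$. The intersection map $\CH_c(\PP^m_F)\to\CH_0(Z)$ sends this cycle to $\prod(d_i-1)!\cdot\zeta$. This class is therefore supported on $W\cap Z$, which is a cone with vertex $P$. Every closed point of the cone is joined to $P$ by a line over its residue field. So the class is a multiple of $[P]$, and we conclude by comparing degrees.
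\end{proof}

\begin{proposition}\label{prop:upper}
Let $X$ be a smooth $(3,3)$ $n$-fold over an algebraically closed field $k$. Then $\Tor(X)$ divides $12$ if $n\geq5$, and it divides $4$ if $n\geq11$.
\end{proposition}

\begin{proof}
Let $X=\{f_1=f_2=0\}$, put $F=k(X)$, and let $P\in X(F)$ be the generic point. Call a class in $\CH_0(X_F)$ \emph{constant} if it comes from $\CH_0(X)$.

Let $n\geq5$. By Lemma \ref{lem:roitman}, the class $36[P]$ is constant. It suffices to show that $24[P]$ is constant as well.

The lines in $X$ through a given point are defined by six equations in $\PP^{n+1}$, so $X$ contains a line $l$. On the plane $\Pi$ spanned by $l$ and $P$, each $f_i$ is the product of the equation of $l$ and a quadratic form $q_i$. The tuples $(f_1,f_2,l,P)$ with $l\subset X$ and $P\in X\setminus l$ form an irreducible variety, on which every pair of conics through $P$ occurs. By specialization (Section \ref{sec:diagonal}) we may take $(f_1,f_2,l)$ to be geometrically generic. Then the two conics meet transversally in four points outside $l$. Write their intersection as $P\sqcup S$, with $S$ \'etale of degree three over $F$.

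The class $[P]+[S]$ is constant. To see this, blow up $l\subset\PP^N$ and subtract the exceptional divisor from the pullbacks of the two cubics. Intersecting with the resulting two divisors and pushing forward to $X_F$ sends $\Pi$ to $[P]+[S]$. But $\Pi$ is a fibre of the projection of the blow-up to $\PP^{N-2}$, and so it is rationally equivalent to a fibre defined over $k$.

Let $P'$ be a closed point of $S$ and put $F'=F(P')$. Over $F'$, the line $l'$ through $P$ and $P'$ meets $l$ in a point $Q$. It is not contained in $X$, and it meets $X$ in the three distinct points $P,P',Q$. Hence the pencil spanned by $f_1,f_2$ has a basis $f,f'$ over $F'$ such that $f$ vanishes on $l'$.

The lines through $Q$ in the cubic $V=\{f=0\}$ are parametrized by a subscheme $Z\subset\PP^{n+1}_{F'}$ defined by forms of degrees $1,2,3$. Since $n+1\geq6$, Lemma \ref{lem:roitman} gives $12([l']-[l])=0$ in $\CH_0(Z)$. By means of the universal line, the same relation holds in $\CH_1(V)$. Intersecting it with $\{f'=0\}$ gives
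\[
12\bigl([P]+[P']-2[Q_0]\bigr)=0\quad\text{in }\CH_0(X_{F'}),
\]
where $Q_0\in l(k)$ is a fixed point. We push this forward to $X_F$ and sum over the closed points of $S$. This shows that $12(3[P]+[S])$ is constant. Hence so is $24[P]$.

Now let $n\geq11$. The variety of three-dimensional linear subspaces of $X$ has expected dimension $4(N-3)-40\geq0$, so $X$ contains such a subspace $\Lambda$ by \cite[Th\'eor\`eme 2.1]{DM98}. On the span $\PP^4_F$ of $\Lambda$ and $P$, each $f_i$ is the product of the equation of $\Lambda$ and a quadratic form. The two quadratic forms define a subscheme $Z\subset X_F$ containing $P$. Apply Lemma \ref{lem:roitman} to $Z$, using a plane contained in $\Lambda$. It shows that $4[P]$ is equivalent to a cycle on $\Lambda_F$, and every such cycle is constant.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
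If $n\leq3$, then $\omega_X=\OO_X(3-n)$ has a nonzero section. So $X$ has no decomposition of the diagonal by \cite[Lemma 2.2]{Tot16}.

Let $n\geq4$. We choose a field $K$ of the same characteristic as $k$. If $n\leq18$ or $\charac k=2$, take $K=k((\pi))$. If $n\geq19$ and $\charac k=0$, take the completion of the maximal unramified extension of $\Q_2$ and adjoin $\pi=2^{1/M}$. In our normalization we then have $|2|=2^{-M}$, and we take $M$ large.

By Propositions \ref{prop:small} and \ref{prop:large}, Corollary \ref{cor:open} applies with $p=2$. Every ball in $K$ is uncountable, so $\Omega$ contains a pair of cubics whose coefficients are algebraically independent over the prime field. It defines a very general $(3,3)$ $n$-fold over $\overline K$ with even torsion order. By Section \ref{sec:diagonal}, $\Tor(X)$ is even as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
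Part (1) is Proposition \ref{prop:upper}. For (2), the preceding argument shows that $\Tor(X)$ is even. The same argument with Proposition \ref{prop:three} and $p=3$ shows that it is divisible by $3$. By (1) it divides $12$.
\end{proof}

\begin{cor}\label{cor:fields}
In each of the following cases, the pairs of cubics over $k_0$ that define a smooth $(3,3)$ $n$-fold of even geometric torsion order are Zariski dense in the space of all pairs:
\begin{enumerate}[label=(\arabic*)]
\item $4\leq n\leq18$, and $k_0=\Q$ or $k_0=\F_p(T)$ for any prime $p$;
\item $n\geq19$, and $k_0=\F_2(T)$ or $k_0=\Q(2^{1/M})$ with $M$ sufficiently large in terms of $n$.
\end{enumerate}
For $n=5$ the same holds for geometric torsion order divisible by $6$.
\end{cor}

\begin{proof}
Choose a finite place of $k_0$, lying above $2$ if $k_0=\Q(2^{1/M})$, and a uniformizer $\pi\in k_0$. Let $K$ be the completion of the maximal unramified extension of the corresponding local field. The set $\Omega$ of Corollary \ref{cor:open} contains a $k_0$-point. So its $k_0$-points contain a product of infinite subsets of $k_0$, which is Zariski dense. Smoothness is a nonempty Zariski open condition, and the first claim follows. For $n=5$, use the $2$-model at one place and the $3$-model at another, and apply weak approximation.
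\end{proof}

\begin{remark}
Two questions are left open. First, Proposition \ref{prop:large} depends on the absence of cross terms in \eqref{eq:key}. It therefore says nothing about fields of odd characteristic, where we do not know whether Theorem \ref{thm:main} holds for $n\geq19$. Second, we do not determine the torsion order exactly. We do not know whether it is divisible by $4$ for any $n\geq5$, nor whether it is divisible by $3$ for $6\leq n\leq10$.
\end{remark}

\begin{thebibliography}{BBPZ26}

\bibitem[BBPZ26]{BBPZ26} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CL17]{CL17} A.~Chatzistamatiou and M.~Levine, \emph{Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017), 1779--1835.

\bibitem[CTO89]{CTO89} J.-L.~Colliot-Th\'el\`ene and M.~Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. \textbf{97} (1989), 141--158.

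\bibitem[CTP16]{CTP16} J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 371--397.

\bibitem[DM98]{DM98} O.~Debarre and L.~Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann. \textbf{312} (1998), 549--574.

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GS06]{GS06} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[Hot26]{Hot26} J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[Kat86]{Kat86} K.~Kato, \emph{Milnor $K$-theory and the Chow group of zero cycles}, Contemp. Math. \textbf{55}, Part I (1986), 241--253.

\bibitem[Kol95]{Kol95} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

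\bibitem[LSc24]{LSc24} J.~Lange and S.~Schreieder, \emph{On the rationality problem for low degree hypersurfaces}, preprint, 2024.

\bibitem[LSk23]{LSk23} J.~Lange and B.~Skauli, \emph{The diagonal of $(3,3)$ fivefolds}, arXiv:2303.00562.

\bibitem[LZ25]{LZ25} J.~Lange and G.~Zhang, \emph{Torsion order and irrationality of complete intersections}, arXiv:2510.24258.

\bibitem[Mer08]{Mer08} A.~Merkurjev, \emph{Unramified elements in cycle modules}, J. Lond. Math. Soc. \textbf{78} (2008), 51--64.

\bibitem[NO22]{NO22} J.~Nicaise and J.~C.~Ottem, \emph{Tropical degenerations and stable rationality}, Duke Math. J. \textbf{171} (2022), 3023--3075.

\bibitem[Ott26]{Ott26} J.~C.~Ottem, \emph{Very general quartic sixfolds are not stably rational}, arXiv:2609.10231.

\bibitem[PS23]{PS23} N.~Pavic and S.~Schreieder, \emph{The diagonal of quartic fivefolds}, Algebr. Geom. \textbf{10} (2023), 754--778.

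\bibitem[Roi80]{Roi80} A.~A.~Roitman, \emph{Rational equivalence of zero-dimensional cycles}, Mat. Zametki \textbf{28} (1980), 85--90.

\bibitem[Ros96]{Ros96} M.~Rost, \emph{Chow groups with coefficients}, Doc. Math. \textbf{1} (1996), 319--393.

\bibitem[Sch19]{Sch19} S.~Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[Sch21]{Sch21} S.~Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[Tot16]{Tot16} B.~Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

\bibitem[Voi15]{Voi15} C.~Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\end{thebibliography}

\end{document}
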